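\documentclass[11pt,reqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\E}{\mathbb E}
\newcommand{\HH}{\mathbb H}
\newcommand{\ii}{\mathrm i}
\newcommand{\sG}{\mathsf G}
\newcommand{\fs}{\mathfrak s}
\newcommand{\cP}{\mathcal P}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\title{GUE statistics for hyperbolic surfaces with random magnetic flux}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $X$ be a closed hyperbolic surface of large area $N$, with a uniform spectral gap and injectivity radius of order $\log N$. Congruence covers of an arithmetic surface are examples. We study the Laplacian of a flat line bundle chosen uniformly from the Jacobian of $X$. At every energy above $1/4$, its eigenvalues converge on the scale of their spacing to the sine process of the GUE, and for most individual bundles the spacing distribution is that of the GUE. We also prove a local law down to the optimal scale, complete delocalization of the eigenfunctions, and Berry's random wave conjecture for this model. The surface is deterministic. Our method resamples the phases of the waves that enter a large ball by adding a closed one-form.
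\end{abstract}

\tableofcontents

\section{Main results I: Spectral statistics and eigenfunctions}

\subsection{Introduction}

Bohigas, Giannoni and Schmit \cite{BGS} conjectured that the eigenvalues of a classically chaotic system have the local statistics of a Gaussian random matrix. Hyperbolic surfaces are the standard test case, and regular graphs are their discrete model.

\paragraph{Regular graphs.}
Bauerschmidt, Huang and Yau \cite{BHY} showed that the Green's function of a random regular graph of large fixed degree is determined by the local geometry down to the optimal spectral scale. Their main tool is a resampling of the boundary of a large ball. The local law was extended to all degrees in \cite{HY} and to random lifts in \cite{HX}. Edge universality \cite{HMY} and bulk universality \cite{OAI,HHW} have followed. These proofs rely on switching edges of a random graph.

\paragraph{Hyperbolic surfaces.}
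To our knowledge, random matrix statistics on the scale of the eigenvalue spacing have not been established for any family of hyperbolic surfaces, deterministic or random. We prove them here for a deterministic surface threaded by Aharonov--Bohm fluxes. Such fluxes leave the classical dynamics unchanged and break time reversal, so the predicted statistics are those of the GUE \cite{BR}.

\smallskip
Throughout, $X=\Gamma\backslash\HH$ is a closed, connected, oriented hyperbolic surface of area $N$, and $N\to\infty$ along a sequence. We assume that, for fixed $\mathfrak g,\mathfrak h>0$,
\begin{equation}\label{hyp}
 \operatorname{inj}(X)\ge \mathfrak g\log N,\qquad \lambda_1(X)\ge\mathfrak h .
\end{equation}
Here $\lambda_1(X)$ is the first nonzero eigenvalue of the Laplacian $\Delta\ge0$. Principal congruence covers of a compact arithmetic surface satisfy \eqref{hyp}, by \cite{BS} and \cite{Sel,JL}. For a real closed one-form $\alpha$, put
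\[
 H=H_\alpha=(d-\ii\alpha)^*(d-\ii\alpha).
\]
Up to a gauge transformation, $H_\alpha$ depends only on the class of $\alpha$ in the Jacobian torus $H^1(X,\mathbb R)/2\pi H^1(X,\mathbb Z)$. We choose this class uniformly, and this is the only randomness. Let $\lambda_k$ be the eigenvalues in increasing order, and let $\psi_k$ be a measurably chosen orthonormal eigenbasis.

\paragraph{Notation.}
We fix a compact interval $I\subset(1/4,\infty)$ of positive length. Constants $c,C$ may depend on $\mathfrak g,\mathfrak h,I$ and on the order of the moment considered. An event is \emph{overwhelming} if it has probability $1-O(N^{-D})$ for every $D$. We write $Y\prec Z$, or $Y=O_\prec(Z)$, if $|Y|\le N^\tau Z$ is overwhelming for every $\tau>0$. For $E=\frac14+\nu^2$, the density of states of $\HH$ is $\varrho=\varrho(E)=\tanh(\pi\nu)/4\pi$. The radial eigenfunction on $\HH$ with eigenvalue $\lambda$ and value $1$ at the center is $\varphi_\lambda(r)$. We abbreviate $\varphi=\varphi_E$ and $\varphi(x,y)=\varphi(d(x,y))$.

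\subsection{Eigenvalue statistics and eigenfunctions}

Let $\mu_E=\sum_k\delta_{\pi\varrho(E)N(\lambda_k-E)}$. Let $\mathrm{Sine}_2$ be the bulk limit of the GUE, normalized to intensity $1/\pi$. Point configurations carry the vague topology.

\begin{theorem}[GUE statistics]\label{t:main}
Assume \eqref{hyp}.
\begin{enumerate}
\item[(i)] For every $E>1/4$, the process $\mu_E$ converges in distribution to $\mathrm{Sine}_2$.
\item[(ii)] For every bounded continuous function $F$ of a configuration,
\[
 \frac1{|I|}\int_IF(\mu_E)\,dE\longrightarrow\E F(\mathrm{Sine}_2)\qquad\text{in probability}.
\]
The empirical distribution of the spacings $\varrho(\lambda_k)N(\lambda_{k+1}-\lambda_k)$, $\lambda_k\in I$, converges in probability to the GUE spacing distribution.
\end{enumerate}
\end{theorem}

Part (ii) concerns the spectrum of a single operator, for all but a vanishing proportion of fluxes. The limit is that of large area at bounded energy. We make no claim about high energies on a fixed surface, or about $\alpha=0$, where arithmetic surfaces are expected to be exceptional \cite{LS}.

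\begin{theorem}[Delocalization]\label{t:deloc}
Assume \eqref{hyp}. Then $\max_{\lambda_k\in I}\|\psi_k\|_\infty\prec N^{-1/2}$.
\end{theorem}

Let $dg$ be the uniform probability measure on $SX=\Gamma\backslash\mathrm{PSL}_2(\mathbb R)$, and fix an origin $o\in\HH$. A frame $g\in SX$ defines a covering map $x\mapsto gx$ from $\HH$ to $X$. On $\HH$, or on an embedded ball, $\alpha$ can be gauged away. We call this the \emph{flat gauge}. It is unique up to a constant phase, and $\psi(gx)$ is always understood in this gauge.

\begin{theorem}[Gaussian waves]\label{t:wave}
Assume \eqref{hyp} and fix $p\ge1$. There is $c>0$ such that, for $N$ large, $E\in I$, and points $x_j,x_j'\in\HH$ within distance $c\log N$ of $o$,
\[
 \E\sum_{\mathbf k,\mathbf l}\bigg|N^p\int\prod_{j=1}^p\psi_{k_j}(gx_j)\overline{\psi_{l_j}(gx'_j)}\,dg
 -\sum_{\sigma\in S_p}\prod_{j=1}^p\delta_{k_jl_{\sigma j}}\,\varphi(x_j,x'_{\sigma j})\bigg|\le N^{-c}.
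\]
The first sum runs over all indices whose eigenvalues lie within $N^{c-1}$ of $E$.
\end{theorem}

Seen from a random point, and with independent uniform phases attached, the functions $\sqrt N\psi_k$ near $E$ therefore converge to independent complex Gaussian waves of variance one. This is Berry's conjecture \cite{Ber} for our model, in the large-volume formulation of \cite{ABL}.

\subsection{Related results}

For random surfaces, the variance of smooth linear statistics agrees with random matrix theory when the genus tends to infinity first and the window shrinks afterwards. See \cite{Rud} for the Weil--Petersson model, and \cite{Naud,MM} for twisted Laplacians. Those windows contain of order $N$ eigenvalues, whereas Theorem~\ref{t:main} resolves individual ones. For eigenfunctions on large surfaces, quantum ergodicity is proved in \cite{LMS}, and sup-norm bounds with a logarithmic gain in \cite{GLST}.

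We borrow the following ideas. Resampling the boundary of a ball comes from \cite{BHY}. The diffusive inequality for $|G|^2$ is related to the $T$-equation of \cite{EKYY}. Section~\ref{s:flow} uses the method of random characteristics \cite{HL,vSW}. The route from eigenvector moments to loop equations is also taken in \cite{HHW}, where the moments come from an entropy argument for random graphs. Finally, we identify the limit with the theorem of Bourgade and Huang \cite{BH}, stated below as Theorem~\ref{t:BH}.

\section{Main results II: Local approximation of the Green's function}

Write $z=\frac14+\nu^2=s(1-s)$ with $s=\frac12-\ii\nu$ and $\im\nu>0$. Let $\sG(r)=\sG_z(r)$ be the kernel of $(\Delta-z)^{-1}$ on $\HH$. It has a logarithmic singularity at $0$. At infinity, $\sG(r)=e^{-sr}(c_s+O(e^{-2r}))$, uniformly on bounded subsets of $\re s\ge\frac12$, and this expansion can be differentiated. Moreover $\im\sG_{E+\ii0}=\pi\varrho\varphi$.

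Let $R=\mathfrak r\log N$, with a small constant $\mathfrak r$ fixed after Lemma~\ref{l:hodge}. Let $\chi(r)$ be a smooth cutoff equal to $1$ for $r\le R$ and to $0$ for $r\ge R+1$. Define $G^0$ to be the operator on $X$ whose kernel in the flat gauge is $(\chi\sG)(d(x,y))$. Put
\[
 G=(H-z)^{-1},\qquad W=G-G^0,\qquad \Lambda=\Lambda(\alpha,z)=\sup_{x,y}|W(x,y)|+e^{-R/2}.
\]
Then
\begin{equation}\label{Weq}
 (H-z)W=W(H-z)=K,
\end{equation}
where $K$ is a smooth radial kernel supported on $R\le r\le R+1$, with all derivatives $O(e^{-R/2})$. By elliptic regularity, all covariant derivatives of $W$ are $O(\Lambda)$.

\begin{theorem}[Local law]\label{t:LL}
Assume \eqref{hyp} and fix $\delta>0$. Uniformly in $z=E+\ii\eta$ with $E\in I$ and $N^{\delta-1}\le\eta\le1$,
\[
 \Lambda\prec\Lambda_\eta:=(N\eta)^{-1/2}+e^{-R/4}.
\]
\end{theorem}

Since $W$ is $CN^2$-Lipschitz in $z$, the bound holds for all such $z$ simultaneously. Write $\im G=(G-G^*)/2\ii$. For $\eta\le N^{-1/2}$ and $d(x,y)\le R$, the theorem and Cauchy's formula for $\partial_zW$ give, in the flat gauge,
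\begin{equation}\label{LLc}
 (\im G)(x,y)=\pi\varrho\,\varphi(x,y)+O_\prec(\Lambda_\eta),\qquad \eta\,G^2(x,y)=O_\prec(\Lambda_\eta).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{t:deloc}]
We have $\sum_{|\lambda_k-E|\le\eta}|\psi_k(x)|^2\le2\eta(\im G)(x,x)$. Apply \eqref{LLc} with $\eta=N^{\delta-1}$ and $\delta$ arbitrary.
\end{proof}

The same argument shows that, with overwhelming probability, every subinterval of $I$ of length $\eta\ge N^{\delta-1}$ contains $O(N\eta)$ eigenvalues. Elliptic regularity gives $\|\nabla\psi_k\|_\infty\prec N^{-1/2}$ for $\lambda_k\in I$. Here and below, $\nabla$ is the covariant derivative. We enlarge $I$ slightly when necessary. We also use the deterministic bound $\#\{\lambda_k\le\lambda\}\le CN(1+\lambda)$, which follows from the diamagnetic inequality for the heat kernel.

\section{Proof outline and main ideas}

\paragraph{Local resampling.}
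A flat connection on a ball is pure gauge, so there is no local randomness to resample. However, for every function $f$ on the circle of directions, the spectral gap provides a closed form on $X$ that equals $df$ on a large ball and has small total mass (Section~\ref{s:geom}). Adding this form to $\alpha$ preserves the uniform measure. It multiplies the wave that arrives from direction $\xi$ by $e^{-\ii f(\xi)}$, up to a small error (Section~\ref{s:res}).

\paragraph{Local law.}
For a rapidly varying random $f$, an entry of $W$ becomes a sum of almost independent terms. Away from the diagonal this bounds $|W|^2$ by its averages over large circles, and then by the Ward identity. On the diagonal it shows that $W(x,x)$ is nearly an eigenfunction of $\Delta$ with a nonreal eigenvalue, and hence is small (Section~\ref{s:LL}).

\paragraph{From the Green's function to eigenfunctions.}
The same resampling shows that the entries of $\im G$ are Gaussian to leading order (Section~\ref{s:gauss}). This is a Hilbert--Schmidt bound on the non-Gaussian part of the moments of the $m$ eigenfunctions in a mesoscopic window. The bound is too weak to control one eigenfunction. We therefore move $\alpha$ by a short Brownian motion (Section~\ref{s:flow}). Each new eigenfunction is spread isotropically over the old window, and for such vectors the Hilbert--Schmidt bound suffices.

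\paragraph{Conclusion.}
Integration by parts on the Jacobian, together with the fourth moments, gives the loop equations of $\mathrm{Sine}_2$ (Section~\ref{s:end}).

\section{Structure of expanding surfaces}\label{s:geom}

Let $A_r$ be the average over geodesic circles of radius $r$. By the mean value property, $A_r=\varphi_\Delta(r)$. In the flat gauge of $\alpha$, the same average is $\varphi_H(r)$.

\begin{lemma}\label{l:mix}
On functions of mean zero, $\|A_r\|_{2\to2}\le Ce^{-cr}$ and $\|\Delta^{-1}\|_{q\to q}\le C\log N$ for $q=1,\infty$. If $\re s'\ge1$, $|\im s'|\ge c$, $|s'|\le C$ and $\|D\|_{C^4}\le C$, then
\begin{equation}\label{resinf}
 \|D\|_\infty\le C\log N\,\|(\Delta-s'(1-s'))D\|_\infty+C/N.
\end{equation}
\end{lemma}

\begin{proof}
For $\lambda\ge\mathfrak h$ we have $|\varphi_\lambda(r)|\le Ce^{-cr}$. On functions of mean zero, $\|e^{-u\Delta}\|_{q\to q}\le\min(1,CNe^{-\mathfrak hu})$, and we integrate over $u$.

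For \eqref{resinf}, constants are treated directly. If $D$ has mean zero and $F=(\Delta-s'(1-s'))D$, then
\[
 D=2\pi\int_0^\infty\sG_{s'(1-s')}(r)\sinh r\,A_rF\,dr .
\]
The weight is bounded. By the Sobolev inequality, $\|A_rF\|_\infty\le\min(\|F\|_\infty,C\sqrt Ne^{-cr})$. Split the integral at a large multiple of $\log N$.
\end{proof}

Let $\Pi$ be the orthogonal projection onto harmonic one-forms on $X$, and let $\Pi^0$ be its analogue on $\HH$. The Bergman kernel of the disc gives
\begin{equation}\label{berg}
 \Pi^0(x,y)=\frac{1}{4\pi\cosh^2(d(x,y)/2)}\times(\text{parallel transport}).
\end{equation}

\begin{lemma}\label{l:hodge}
We have $|\Pi(x,y)|\le C$ and $\int|\Pi(x,y)|\,dy\le C\log N$. For $1\le u\le c\log N$, there is an isometry-invariant kernel $\Pi_u$ on $\HH$, of range $Cu$, such that
\[
 \|\Pi-\Pi_u\|_{L^2(X)\to L^2(X)}+\sup_{X\times X}|\Pi-\Pi_u|+\|(\Pi_u-\Pi^0)(o,\cdot)\|_{L^2\cap L^\infty(\HH)}\le Ce^{-cu}.
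\]
\end{lemma}

\begin{proof}
Let $\Delta_1$ be the Hodge Laplacian on one-forms. The difference $e^{-\Delta_1}-\Pi$ is the sum of $de^{-\Delta/2}\Delta^{-1}e^{-\Delta/2}d^*$ and its conjugate by the Hodge star. Lemma~\ref{l:mix} gives the $L^1$ bound.

The nonzero spectrum of $\Delta_1$ lies above $\mathfrak h$ on $X$, and above $1/4$ on $\HH$. So $e^{-u\Delta_1}$ converges exponentially to $\Pi$ and $\Pi^0$, respectively, in operator norm and, by parabolic smoothing, in the kernel norms above. This also shows that $\Pi$ is bounded. Let $\Pi_u$ be the kernel of $e^{-u\Delta_1}$ on $\HH$, restricted to $r\le Cu$. By the Bochner formula the full kernel is dominated by that of $e^ue^{-u\Delta}$. For $C$ large, the discarded tail and its sum over $\Gamma$ are therefore $O(e^{-u})$ in all these norms.
\end{proof}

In particular, there is $c_0>0$ such that $|\Pi-\Pi^0|\le N^{-c_0}$ at distances up to $\frac12\mathfrak g\log N$. We fix $\mathfrak r=\frac1{20}\min(1,\mathfrak g,c_0)$.

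Given a center $o\in X$, identify $B=B_{3R}(o)$ with a ball in $\HH$, with polar coordinates $(r,\xi)$. Fix a smooth step function $\phi$, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. For real $f\in C^\infty(S^1)$, put $\tilde f=\phi(2r-1)f(\xi)$.

\begin{lemma}\label{l:form}
There is a closed form $\omega=\omega_f$ on $X$, equal to $d\tilde f$ on $B$, such that $|\omega|+|\nabla\omega|$ is at most $C\|f\|_{C^4}e^{-r}$ on $B$, is at most $CR^2\|f\|_{C^4}e^{-3R}$ outside $B$, and has integral at most $CR^2\|f\|_{C^4}$.
\end{lemma}

\begin{proof}
Normalize $\|f\|_{C^4}=1$. Let $\beta=(1-\phi(r-3R-2))\,d\tilde f$. The function $*d\beta$ has mean zero, is supported in an annulus of area $O(e^{3R})$, and has $C^1$ norm $O(e^{-3R})$. With the appropriate sign, $\gamma=\pm*d\Delta^{-1}{*d\beta}$ makes $\beta+\gamma$ closed. By Lemma~\ref{l:mix} and local elliptic estimates, $|\gamma|+|\nabla\gamma|$ has supremum $O(Re^{-3R})$ and integral $O(R)$.

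On $B_{3R+2}(o)$ the form $\gamma$ is closed, so $\gamma=dF$ with $|F|\le CR^2e^{-3R}$. Take
\[
 \omega=\beta+\gamma-d\big[(1-\phi(r-3R))F\big].\qedhere
\]
\end{proof}

\section{Local resampling by closed forms}\label{s:res}

In this section and the next, $\re\nu$ lies in a compact subset of $(0,\infty)$ and $0<\im\nu\le3/2$. We work in the flat gauge on $B$.

\subsection{Boundary values}

For $v\in C^\infty(S^1)$ and an inner radius $t\in[1,R/2]$, define
\[
 u_v=\phi(r-t)\sG(r)v(\xi),\qquad \kappa_v=(\Delta-z)u_v,\qquad T(v)\psi=\int\chi\kappa_v\psi .
\]
Thus $\kappa_v$ is a source that radiates an outgoing wave with profile $v$, and $T(v)$ measures the incoming part of $\psi$. It is a finite-radius version of Helgason's boundary value \cite{Hel}. We take $t=1$ unless we say otherwise. In polar coordinates,
\begin{equation}\label{kap}
 |\kappa_v|\le C\big(\|v\|_\infty+e^{-2t}\|v''\|_\infty\big)\,e^{-t/2}e^{-5(r-t)/2}\,\mathbf 1(r\ge t,\ \xi\in\operatorname{supp}v).
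\end{equation}
We write $T(v)W$ for the function $y\mapsto T(v)W(\cdot,y)$. Applying $T(v')$ to it gives a number $S(v\otimes v')$. This defines a linear functional $S$ on $C^\infty(S^1\times S^1)$. Let $P_x(\xi)=(\cosh r_x-\sinh r_x\cos(\xi-\xi_x))^{-1}$ be the Poisson kernel.

\begin{lemma}\label{l:T}
\begin{enumerate}
\item[(i)] We have $G^0(\chi\kappa_v)=\chi u_v+O(\|v\|_{C^2}e^{-R/2})$ in $C^1(X)$. The same holds when $\chi\kappa_v$ acts on the left.
\item[(ii)] Suppose that $|(\Delta-z)\psi|\le\mathsf e$ on $B$. If $r_x\le t\le R/2$, then
\[
 \psi(x)=T(P_x^s)\psi+O\big(e^{Ct}(\mathsf e+e^{-R/2}\|\psi\|_\infty)\big),
\]
and this identity can be differentiated once in $x$. Changing the inner radius from $1$ to $t$ changes $T(v)\psi$ by $O(e^t\|v\|_\infty\mathsf e)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) On $\HH$ we have $\sG*\kappa_v=u_v$, because $u_v\in L^2$. The errors from the cutoffs are bounded using \eqref{kap} and $|\sG|+|\sG'|\le Ce^{-r/2}$ for $r\ge1$.

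(ii) Put $w=\sG(d(x,\cdot))-u_{P_x^s}$. By the law of cosines, $|w|+|\nabla w|\le e^{Ct}e^{-3r/2}$ for $r\ge t+2$. Hence $\|w\|_1\le e^{Ct}$. Now
\[
 (\Delta-z)(\chi w)=\delta_x-\chi\kappa_{P_x^s}+[\Delta,\chi]w,
\]
and the last term has mass at most $e^{Ct}e^{-R/2}$. Pair this with $\psi$. The same bounds hold for $\nabla_xw$. For the last claim, the two profiles differ by a compactly supported function of mass $O(e^t\|v\|_\infty)$.
\end{proof}

By \eqref{Weq}, part (ii) applies to $W$ in each variable, with $\mathsf e=Ce^{-R/2}$.

\subsection{The effect of a closed form}

The next proposition assumes a bound for only one of the two connections. This allows us to use it in a continuity argument without accumulating exceptional events.

\begin{proposition}\label{p:rot}
There is a constant $C_*$ with the following property. Let $M\ge R^2$, $\|f\|_{C^4}\le M^5$ and $\alpha'=\alpha+\omega_f$. Suppose that $\Lambda'=\Lambda(\alpha',z)\le M^{-C_*}$. Then, for $\|v\|_{C^2},\|v'\|_{C^2}\le1$,
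\begin{align}
 \big|T(v)W_{\alpha'}(y)-T(ve^{-\ii f})W_\alpha(y)\big|&\le M^C\big(\Lambda'^2+\Lambda'e^{-d(o,y)/6}+e^{-R/2}\big),\label{rot1}\\
 \big|S_{\alpha'}(v\otimes v')-S_\alpha(ve^{-\ii f}\otimes v'e^{\ii f})\big|&\le M^C\big(\Lambda'^2+e^{-R/2}\big).\label{rot2}
\end{align}
Each $T$ and $S$ is taken in the flat gauge of its own connection. The free variable $y$ in \eqref{rot1} is in a common gauge.
\end{proposition}

\begin{proof}
Primes refer to $\alpha'$. Choose the gauge in which $\alpha=0$ on $B$. Then $H'=e^{\ii\tilde f}\Delta e^{-\ii\tilde f}$ on $B$. The operator $V=H'-H$ has first order, with coefficients bounded by $M^C(|\omega|+|\nabla\omega|)$. Its integrals against $G'$ satisfy, for $1\le t'\le R$,
\begin{equation}\label{Vint}
\begin{aligned}
 \int|VG'(w,y)|\,dw&\le M^C\big(\Lambda'+e^{-d(o,y)/6}\big),\\
 \int_{d(o,w)\ge t'}|VG'(w,y)|\,dw&\le M^C\big(\Lambda'+e^{-t'/3}\big).
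\end{aligned}
\end{equation}
Indeed, by Lemma~\ref{l:form}, $W'$ and the region outside $B$ contribute at most $M^C\Lambda'$. For the remaining term, $e^{-r}\mathbf 1(r\ge t')$ has $L^{3/2}$ norm $O(e^{-t'/3})$. Also, $|G'^0|+|\nabla G'^0|$ is bounded in $L^3$ away from its integrable singularity. This proves the second bound. The first follows on splitting at $r=d(o,y)/2$.

\smallskip\noindent\emph{Step 1: one variable.}
Regard $u=u_{ve^{-\ii f}}$ as a row vector, and put
\[
 \kappa=\chi\cdot[u(H-z)],\qquad \kappa'=\chi\cdot[u(H'-z)]=\chi\kappa_ve^{-\ii\tilde f}.
\]
Then $\psi:=\kappa W$ equals $T(ve^{-\ii f})W_\alpha$, and $\psi':=\kappa'W'$ equals $T(v)W_{\alpha'}$. Where $d\chi\neq0$, the form $\omega$ is purely angular, so $\kappa'-\kappa=(\chi u)V$. The resolvent identity gives
\[
 \kappa'G'-\kappa G=(\chi u-\kappa G)VG'.
\]
By Lemma~\ref{l:T}(i), both $\kappa G^0$ and $\kappa'G'^0$ equal $\chi u+O(M^Ce^{-R/2})$. Therefore, uniformly on $X$,
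\begin{equation}\label{master}
 \psi'-\psi=-\psi VG'+O(M^Ce^{-R/2}).
\end{equation}

\noindent\emph{Step 2: two variables.}
Let $\hat u=u_{v'e^{\ii f}}$, $\hat\kappa=\chi(H-z)\hat u$ and $\hat\kappa'=\chi(H'-z)\hat u$. As before, $V(\chi\hat u)=\hat\kappa'-\hat\kappa$, and $G'\hat\kappa'=\chi\hat u+O(M^C\Lambda')$ in $C^1$. Pairing \eqref{master} with $\hat\kappa'$ gives
\begin{equation}\label{master2}
 \psi'\hat\kappa'=\psi\hat\kappa+O\big(M^C(\Lambda'\|\psi\|_\infty+e^{-R/2})\big).
\end{equation}
The two main terms are those of \eqref{rot2}.

\smallskip\noindent\emph{Step 3: the size of $\psi$.}
By \eqref{Vint}, \eqref{master} and \eqref{master2}, it remains to show that $\|\psi\|_\infty\le M^C\Lambda'$. We know this for $\psi'$. Take $t'$ to be a large multiple of $\log M$. Then \eqref{master} and \eqref{Vint} give
\[
 \|\psi\|_\infty\le M^C\Big(\Lambda'+\sup_{B_{t'}(o)}|\psi|\Big)+\tfrac12\|\psi\|_\infty .
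\]
For $y\in B_{t'}(o)$, use \eqref{master2} with $v'e^{\ii f}=P_y^s$, a function of $C^2$ norm at most $M^C$. With Lemma~\ref{l:T}(ii), this gives $|\psi(y)|\le M^C\Lambda'(1+\|\psi\|_\infty)$. The two inequalities prove the claim if $C_*$ is large. A large $C_*$ also ensures that $t'\le R/2$, since $\Lambda'\ge e^{-R/2}$.
\end{proof}

By Fourier expansion, \eqref{rot2} extends to all test functions $\Phi(\xi,\xi')$, with a factor $\|\Phi\|_{C^{10}}$.

\subsection{Random phases}\label{s:phases}

Let $M=e^t$ be a multiple of $3$ that is of the order of a small power of $N$. Let $\zeta_a$, $a\in\mathbb Z/M$, be a nonnegative smooth partition of unity with $\|\zeta_a^{(j)}\|_\infty\le C_jM^j$, where $\zeta_a$ is supported in the arc $I_a=\frac{2\pi}M(a-1,a+1)$. Let $\theta_a$ be independent copies of a random variable that has all moments and whose characteristic function is supported in $(-\frac12,\frac12)$. Set
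\[
 f=\sum_a\theta_a\zeta_a,\qquad \alpha'=\alpha+\omega_f,
\]
with $\theta$ independent of $\alpha$. \emph{The class of $\alpha'$ is again uniform.} The bound $\|f\|_{C^4}\le M^5$ is overwhelming. On $I_a$, the function $f$ depends only on $\theta_{a-1},\theta_a,\theta_{a+1}$. At each point some $\zeta_a$ is at least $1/2$, so
\begin{equation}\label{cent}
 \E e^{\ii f(\xi)}=\E e^{\ii f(\xi)+\ii f(\xi')}=0\qquad\text{for all }\xi,\xi'.
\end{equation}
A test function is \emph{adapted} to $I_a$, or to $I_a\times I_b$, if it is supported there and its derivatives of order $j\le10$ are bounded by $M^j$. For such functions we use \eqref{kap} with inner radius $t$. The associated kernel then has mass $O(M^{-1/2})$ in each variable.

\section{Proof of the local law}\label{s:LL}

Fix a small $\delta>0$ with $N^{-\delta}\ge e^{-R/8}$. Let $n=N\im\nu\ge N^{3\delta}$ and $\Omega=\{\Lambda\le N^{-\delta}\}$. We say that an estimate holds \emph{on $\Omega$} if it holds after its left side is multiplied by $\mathbf 1_\Omega$. Below, $t=\epsilon\log N+o(1)$, where $\epsilon>0$ is sufficiently small depending on $\delta$. We put
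\[
 \varepsilon=\Lambda^2+e^{-R/4}+n^{-1/2},\qquad \mathsf e(t)=e^{-ct}\Lambda+e^{Ct}\varepsilon,
\]
where $c$ and $C$ do not depend on $\epsilon$. On $\Omega$ all derivatives of $W$ are bounded. Estimates at fixed points therefore extend to all points by a net.

\subsection{Away from the diagonal}

\begin{lemma}\label{l:off}
On $\Omega$, we have $\sup_{d(x,y)\ge t}|W(x,y)|\prec\mathsf e(t)$.
\end{lemma}

\begin{proof}
Fix $y$ and a center $o$ with $d(o,y)\ge C_1t$. Here $C_1$ is so large that the middle term of \eqref{rot1}, for adapted $v$, is at most $M^{-2}\Lambda'$. Let $b_a(\alpha)$ be the supremum of $|T(v)W_\alpha(y)|$ over all $v$ adapted to $I_a$.

Given $\alpha$, the variables $T(\zeta_ae^{-\ii f})W_\alpha(y)$ are centered by \eqref{cent}. They are independent within each residue class of $a$ modulo $3$, and their $L^q$ norms are at most $C_qb_a(\alpha)$. The Marcinkiewicz--Zygmund inequality gives
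\[
 |T(e^{-\ii f})W_\alpha(y)|^2\prec\sum_ab_a(\alpha)^2 .
\]
Suppose that $\alpha'\in\Omega$. Then \eqref{rot1} and Lemma~\ref{l:T} replace the left side by $|W_{\alpha'}(o,y)|^2$. They also replace $b_a(\alpha)$ by $O_\prec(b_a(\alpha'))$, because multiplication by $e^{\ii f}$ preserves adaptedness up to a factor $O_\prec(1)$. The total error is $O_\prec(\mathsf e(t)^2)$, evaluated at $\alpha'$. The resulting inequality involves only $\alpha'$, which is uniform, so it also holds for $\alpha$.

Put $U=|W(\cdot,y)|^2$. By \eqref{kap} and Cauchy--Schwarz, $\sum_ab_a^2\le C\,\mathcal MU(o)+\mathsf e(t)^2$. Here $\mathcal M$ is the Markov operator whose radial kernel is proportional to $e^{-5r/2}\mathbf 1(t\le r\le2t)$. The part $r>2t$ has been absorbed in the error. Thus, on $\Omega$ and at all points of $X$,
\begin{equation}\label{Tineq}
 U\prec\mathcal MU+\mathsf e(t)^2+\Lambda^2\mathbf 1_{Y},\qquad Y=B_{C_1t}(y).
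\end{equation}

The kernel of $\mathcal M$ is bounded. By Lemma~\ref{l:mix}, $\mathcal M$ has norm at most $Ce^{-ct}$ on $L^2$ functions of mean zero. So the kernel of $\mathcal M^J$ is at most $2/N$ for some $J=O(1/\epsilon)$. Similarly, there is a constant $j_0$, independent of $\epsilon$, such that $\mathcal M^j\mathbf 1_Y\le e^{-t}$ for $j\ge j_0$. For $j<j_0$, this function vanishes outside the ball of radius $C_2t=(C_1+2j_0)t$ about $y$. Iterating \eqref{Tineq} $J$ times gives, outside that ball,
\[
 U\prec\frac1N\int U+\mathsf e(t)^2 .
\]
The Ward identity $\int|G(w,y)|^2dw=(\im G)(y,y)/\im z$ and the bound $\int|G^0(w,y)|^2dw\le CR$ give $N^{-1}\int U\prec1/n$. Finally, replace $t$ by $t/C_2$.
\end{proof}

\subsection{Near the diagonal}

\begin{lemma}\label{l:S}
If $\Phi$ is smooth and deterministic and $\Phi(\xi,\xi)=0$, then on $\Omega$ we have $S(\Phi)\prec\|\Phi\|_{C^{10}}\,\mathsf e(t)$.
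\end{lemma}

\begin{proof}
Normalize $\|\Phi\|_{C^{10}}=1$. We prove the claim for $\alpha'$. Decompose $\Phi$ into the blocks $\Phi_{ab}=(\zeta_a\otimes\zeta_b)\Phi$. By \eqref{kap} in both variables, a function $\Psi$ adapted to $I_a\times I_b$ satisfies
\begin{equation}\label{block}
 |S(\Psi)|\le CM^{-1}\sup|W(w,w')|+M^Ce^{-R/2}.
\end{equation}
The supremum is over points $w,w'$ in the two sectors, with radii between $t$ and $R+1$.

There are $O(M^{5/4})$ blocks with $|a-b|\le M^{1/4}$. Since $\Phi$ vanishes on the diagonal, each is $O(M^{-3/4})$ times an adapted function. By \eqref{block}, they contribute $O(M^{-1/2}\Lambda'+M^Ce^{-R/2})$.

For the other blocks, \eqref{rot2} replaces $S_{\alpha'}(\Phi_{ab})$ by
\[
 Z_{ab}=S_\alpha\big(\Phi_{ab}\,e^{-\ii f(\xi)+\ii f(\xi')}\big).
\]
Let $b(\alpha)$ be the supremum of $|S_\alpha(\Psi)|$ over functions adapted to one of these blocks. Expand $\E_\theta|\sum Z_{ab}|^{2q}$. By \eqref{cent}, a term vanishes if one of its $4q$ indices is at distance at least $3$ from all the others. This leaves $O(M^{2q})$ terms, so $\sum Z_{ab}\prec Mb(\alpha)$.

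Use \eqref{rot2} again to pass from $b(\alpha)$ to $b(\alpha')$. In \eqref{block} we now have $d(w,w')\ge t/2-C$. Lemma~\ref{l:off} therefore gives $Mb(\alpha')\prec\mathsf e(t)$, after adjusting constants.
\end{proof}

\begin{lemma}\label{l:near}
On $\Omega$, we have $\sup_{d(x,y)\le t}|W(x,y)|\prec\mathsf e(t)$.
\end{lemma}

\begin{proof}
Let $t\le t_2\le t_3$, where $t_2$ and $t_3$ are constant multiples of $t$ chosen below. Put $D(x)=W(x,x)$. By \eqref{Weq},
\[
 \Delta D=2zD-2\nabla_x\cdot\nabla_yW|_{y=x}+O(e^{-R/2}).
\]
At $x=o$ we have $P_x^s=1$ and $\nabla_xP_x^s=s(\cos\xi,\sin\xi)$. Since $2z-2s(1-2s)=2s^2$, Lemma~\ref{l:T}(ii) gives
\[
 \big(\Delta-2s(1-2s)\big)D(o)=2s^2S\big(1-\cos(\xi-\xi')\big)+O(e^{-R/2}).
\]
The test function vanishes on the diagonal. Lemma~\ref{l:S} and \eqref{resinf}, with $s'=2s$, imply that $\|D\|_\infty\prec\mathsf e(t_3)$.

Now take $o=x$ and $v=P_y^s$. Let $x_\vartheta$ be the point with polar coordinates $(t_2,\vartheta)$, and put
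\[
 \Psi(\xi,\xi')=\frac1{\mathsf c}\int v(\vartheta)P^s_{x_\vartheta}(\xi)P^s_{x_\vartheta}(\xi')\,d\vartheta,\qquad \mathsf c=\int P^{2s}_{x_\vartheta}(\xi)\,d\vartheta .
\]
The number $\mathsf c$ does not depend on $\xi$. Since $\int_{\mathbb R}(1+u^2)^{-2s}du=\sqrt\pi\,\Gamma(2s-\frac12)/\Gamma(2s)\neq0$, we have
\[
 |\mathsf c|\asymp\int|P_{x_\vartheta}^{2s}|\,d\vartheta\asymp e^{(2\re s-1)t_2}.
\]
So $P^{2s}/\mathsf c$ is an approximate identity, and $\Psi(\xi,\xi)=v(\xi)+v_1(\xi)$ with $\|v_1\|_{C^2}\le e^{Ct-t_2/2}$.

The function $\Phi=1\otimes(v+v_1)-\Psi$ vanishes on the diagonal and has $C^{10}$ norm at most $e^{Ct_2}$. By Lemma~\ref{l:T}(ii), up to errors $e^{Ct_2}e^{-R/2}$, we have $W(x,y)=S(1\otimes v)$ and $S(\Psi)=\mathsf c^{-1}\int v(\vartheta)D(x_\vartheta)\,d\vartheta$. Hence
\[
 |W(x,y)|\prec e^{Ct-t_2/2}\Lambda+e^{Ct_2}\mathsf e(t_3).
\]
Choose first $t_2/t$ and then $t_3/t_2$ to be large constants.
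\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:LL}]
The lemmas give $\Lambda\prec e^{-ct}\Lambda+e^{Ct}\varepsilon$ on $\Omega$. For small $\epsilon$, the terms containing $\Lambda$ can be absorbed on the left. Since $\epsilon$ is arbitrary, $\Lambda\prec e^{-R/4}+n^{-1/2}$ on $\Omega$. Thus, for each $z$, the event $\frac12N^{-\delta}<\Lambda\le N^{-\delta}$ has probability $O(N^{-D})$ for every $D$.

At $\im\nu=3/2$ we have $\re s=2$. The expansion of $G$ as a sum over $\Gamma$ then converges absolutely and gives $\Lambda\le Ce^{-R/2}$. Decrease $\im\nu$ in steps of $N^{-4}$, and use the Lipschitz bound and a union bound. This shows that $\Omega$ is overwhelming down to $n=N^{3\delta}$. Since $\delta$ is arbitrarily small and $\im z\asymp\im\nu$, the theorem follows.
\end{proof}

\section{Gaussian moments in a mesoscopic window}\label{s:gauss}

Fix $p_0\ge1$. Put $m=e^{R/(10p_0)}$, $\eta=m/N$ and $z=E+\ii\eta$, so that $\Lambda\prec m^{-1/2}$. Define
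\[
 \cP=\eta\im G=\frac{\eta^2}{(H-E)^2+\eta^2},\qquad m'=\frac\pi2\varrho m .
\]
Since $2\cP^2=\eta\im G-\eta^2\re G^2$, the estimate \eqref{LLc} gives, for $d(x,y)\le R$,
\begin{equation}\label{P2}
 N\cP^2(x,y)=m'\big(\varphi(x,y)+O_\prec(m^{-1/2})\big),\qquad \tr\cP^2=m'\big(1+O_\prec(m^{-1/2})\big).
\end{equation}

We use exponential mixing in the following form \cite{Rat,CHH}. If $q,q'\in L^2(SX)$ have mean zero and $h\in\mathrm{PSL}_2(\mathbb R)$, then
\begin{equation}\label{ratner}
 \Big|\int q(gh)\overline{q'(g)}\,dg\Big|\le Ce^{-c\,d(o,ho)}\|q\|_*\|q'\|_*,\qquad\|q\|_*=\|q\|_2+\|\partial_\vartheta q\|_2 .
\end{equation}
Here $\partial_\vartheta$ generates rotation of the frame, and $c,C$ depend only on $\mathfrak h$.

Let $g,g'$ be independent uniform frames, and put $\Xi(x,y)=N\cP(gx,g'y)/\sqrt{m'}$.

\begin{lemma}\label{l:clt}
There is $c>0$ such that, for $p\le p_0$ and all points within distance $c\log N$ of $o$,
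\[
 \E\prod_{j=1}^p\Xi(x_j,y_j)\overline{\Xi(x_j',y_j')}=\sum_{\sigma\in S_p}\prod_{j=1}^p\varphi(x_j,x'_{\sigma j})\varphi(y_j,y'_{\sigma j})+O(N^{-c}).
\]
\end{lemma}

\begin{proof}
Let $M=e^t$ be a sufficiently small power of $m$. Let the points lie in $B_{t_1}(o)$, where $t_1/t$ is a sufficiently small constant. Call an error \emph{negligible} if its expected absolute value is $O(N^{-c})$. All quantities below are polynomially bounded, so we may ignore the complements of overwhelming events.

We have $\Xi\prec\sqrt m$ always, and $\Xi\prec1$ if $d(go,g'o)>5R$. The remaining pairs of frames have probability $O(e^{5R}/N)$, so their contribution is negligible.

\smallskip\noindent\emph{Step 1: conditional moments.}
Resample at the center $go$. Since $\alpha'$ is uniform, we may compute with $\alpha'$. Apply Lemma~\ref{l:T} and \eqref{rot1} to $G_\alpha(z)$, and to $G_\alpha(z)^*=\overline{G_{-\alpha}(z)}$. Near $g'o$, the two flat gauges differ by $O(M^Ce^{-2R})$. Up to an error $O_\prec(M^Cm^{-1/2})$, we obtain $\Xi_{\alpha'}(x,y)=\sum_aZ_a(x,y)$, where
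\[
 Z_a(x,y)=\sqrt m\sum_\pm\int\kappa^\pm_a(w)\,\psi^\pm(gw)\,dw,\qquad\psi^+=W_\alpha(\cdot,g'y),\quad\psi^-=W_\alpha^*(\cdot,g'y).
\]
Up to constants, $\kappa_a^+=\chi\kappa_v$ with $v=\zeta_aP_x^se^{-\ii f}$ and inner radius $t$. The kernel $\kappa_a^-$ is the same with $\bar s,\bar\sG$ in place of $s,\sG$. By \eqref{kap}, $Z_a\prec e^{Ct_1}M^{-1/2}$.

Condition on $\alpha,g,g'$. The $Z_a$ are centered, and groups of them with indices at distance at least $3$ are independent. By \eqref{cent}, the expectation of a product of two unconjugated $Z$'s vanishes. In the expansion of the moment, a nonzero term has no isolated index. All but $O(M^{p-1})$ of these terms consist of $p$ separated pairs. So, up to a negligible error, the conditional moment is the sum over $\sigma$ of products of the covariances
\[
 \mathcal C(g)=\sum_{|a-b|\le2}\E_\theta\,Z_a(x,y)\overline{Z_b(x',y')} .
\]
This formula makes sense for all $g$, and $\mathcal C\prec e^{Ct_1}$.

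\smallskip\noindent\emph{Step 2: the covariance is almost independent of $g$.}
Let $h_a\in\mathrm{PSL}_2(\mathbb R)$ move $o$ to radius $t$ in the direction of $I_a$. Then $\mathcal C(g)=M^{-1}\sum_aq_a(gh_a)$, where $q_a(g)$ is a sum of four terms of the form
\[
 m\iint c_a(w,w')\,\psi(gw)\overline{\psi'(gw')}\,dw\,dw',\qquad |c_a(w,w')|\le e^{Ct_1}e^{-\frac52(d(o,w)+d(o,w'))}.
\]
The kernels $c_a$ are deterministic. The functions $\psi,\psi'$ are the $\psi^\pm$ associated with $y,y'$. They and their gradients are $O_\prec(m^{-1/2})$. Rotation of the frame moves $w$ at speed at most $e^{d(o,w)}$, so $\|q_a\|_*\prec e^{Ct_1}$. Moreover $d(h_ao,h_bo)\ge2\log|a-b|-C$. By \eqref{ratner}, the variance of $\mathcal C$ in $g$ is $O_\prec(e^{Ct_1}M^{-c})$, which is negligible.

\smallskip\noindent\emph{Step 3: the covariance is almost deterministic.}
The mean value property gives
\[
 m\int\psi(gw)\overline{\psi'(gw')}\,dg=\eta\,\big\langle\psi',\varphi_H(d(w,w'))\psi\big\rangle .
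\]
We have $|\varphi_\lambda(r)-\varphi(r)|\le C|\lambda-E|$, $\|\psi\|_2\prec\eta^{-1/2}$ and, by \eqref{Weq}, $\|(H-E)\psi\|_2\prec1$. The right side is therefore $\varphi(w,w')\,\eta\langle\psi',\psi\rangle+O_\prec(\sqrt\eta)$. Up to $O_\prec(\sqrt\eta)$, the number $\eta\langle\psi',\psi\rangle$ is the entry at $(g'y',g'y)$ of $\im G$, $\eta G^2$ or $\eta G^{*2}$. By \eqref{LLc}, it is deterministic up to $O_\prec(m^{-1/2})$.

So $\mathcal C$ equals a deterministic number up to a negligible error. The case $p=1$ identifies this number as
\[
 \E\,\Xi(x,y)\overline{\Xi(x',y')}=\frac1{m'}\,\E\tr\big[\cP^2\varphi_H(d(x,x'))\varphi_H(d(y,y'))\big].
\]
By \eqref{P2}, this is $\varphi(x,x')\varphi(y,y')+O(N^{-c})$.
\end{proof}

For fixed points $x_j,x_j'$, let $\mathcal F_\alpha$ be the form in $2p$ functions given by
\[
 \mathcal F_\alpha=N^p\int\prod_ju_j(gx_j)\overline{u_j'(gx_j')}\,dg-\sum_\sigma\prod_j\varphi(x_j,x'_{\sigma j})\langle u'_{\sigma j},u_j\rangle .
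\]
Let $\mathsf T$ be the tensor obtained by composing each argument with $\cP^{1/2}$.

\begin{proposition}\label{p:HS}
For $p\le p_0$ and points as in Lemma~\ref{l:clt}, we have $\E\|\mathsf T\|_{\mathrm{HS}}^2\le m^pN^{-c}$.
\end{proposition}

\begin{proof}
Write $\mathsf T=\mathsf T_0-\sum_\sigma k_\sigma\mathsf T_\sigma$, where $k_\sigma=\prod_j\varphi(x_j,x'_{\sigma j})$. Lemma~\ref{l:clt}, with $y_j=x_j$ and $y_j'=x_j'$, gives
\[
 \E\|\mathsf T_0\|^2=m'^p\Big(\sum_\sigma k_\sigma^2+O(N^{-c})\Big).
\]
By \eqref{P2},
\[
 \langle\mathsf T_\sigma,\mathsf T_0\rangle=\int\prod_jN\cP^2(gx_j,gx'_{\sigma j})\,dg=m'^p\big(k_\sigma+O_\prec(m^{-1/2})\big).
\]
Finally, $\langle\mathsf T_\sigma,\mathsf T_{\sigma'}\rangle$ is a product of traces of even powers of $\cP$, one for each cycle of $\sigma^{-1}\sigma'$. It equals $m'^p(1+O_\prec(m^{-1/2}))$ if $\sigma=\sigma'$. Otherwise it is $O_\prec(m^{p-1})$, since $0\le\cP\le1$. The leading terms cancel.
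\end{proof}

\section{Brownian motion on the Jacobian}\label{s:flow}

From now on $\nu=\sqrt{E-1/4}$. Let $\omega_j$ be an orthonormal basis of real harmonic forms, and let $\partial_j$ be the derivative with respect to $\alpha$ in the direction $\omega_j$. Then
\[
 V_j:=\partial_jH=2\ii\,\omega_j\cdot\nabla,\qquad\partial_jV_j=2|\omega_j|^2 .
\]
By Bessel's inequality and Lemma~\ref{l:hodge}, every one-form $J$ satisfies
\begin{equation}\label{bessel}
 \sum_j\Big|\int\omega_j\cdot J\Big|^2\le\min\big(\|J\|_2^2,\,C\|J\|_1^2\big).
\end{equation}

\subsection{The self-energy}

Put $\Sigma(z)=\sum_jV_jG(z)V_j-\sum_j|\omega_j|^2$ and $\mathsf v=4\int_0^\infty\tanh(r/2)\varphi'(r)^2dr$.

\begin{lemma}\label{l:self}
We have $\pi\varrho\mathsf v=\nu/\pi$. For $z=E+\ii\eta$ with $N^{\delta-1}\le\eta\le N^{-1/2}$,
\[
 \Sigma(z)=\frac{\ii\nu}\pi+\mathcal E+h(H),\qquad\|\mathcal E\|\prec\Lambda_\eta,\qquad|h(\lambda)|\le C\min(1,|\lambda-z|).
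\]
\end{lemma}

\begin{proof}
The kernel of $\sum_jV_jWV_j$ is bounded by $C\Lambda|\Pi(x,y)|$, so this operator has norm $O(\Lambda\log N)$. In the rest of $\Sigma$, replace $\Pi$ by $\Pi^0$. The difference $\Pi-\Pi^0$ is harmonic in each variable, so it is $O(N^{-c_0})$ with all derivatives at distances up to $R+1$. The error is thus an operator of order zero and norm $O(N^{-c_0}e^R)$.

What remains is an invariant operator. It has order zero near the diagonal and kernel $O(e^{-3r/2})$ away from it, so it is a bounded function of $H$. Applying it to $\varphi_\lambda$ at the center, and using \eqref{berg}, shows that this function is
\[
 4\int_0^\infty\tanh(r/2)\,(\chi\sG_z)'\,\varphi_\lambda'\,dr-\frac1{2\pi}.
\]
For $z$ and $\lambda$ near $E$, it is Lipschitz in both variables, and removing $\chi$ costs $O(e^{-R})$.

It remains to evaluate it at $\lambda=E$ and $z=E+\ii0$. Both $\sG$ and $\varphi$ then solve $u''+\coth r\,u'+Eu=0$. It follows that $\tanh(r/2)\sG'\varphi'=\mathcal I'$, where
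\[
 \mathcal I=\sinh^2(r/2)\,(\sG'\varphi'+E\sG\varphi)+\tfrac14\sinh r\,(\sG\varphi)'.
\]
We have $\mathcal I(0)=-1/8\pi$. At infinity $\sG'\sim-s\sG$, so $\mathcal I=\frac{\ii\nu}4e^r\sG(\varphi'+s\varphi)+o(1)$. The Wronskian identity $2\pi\sinh r\,(\sG\varphi'-\sG'\varphi)=1$ gives $\mathcal I(\infty)=\ii\nu/4\pi$. The value is therefore $\ii\nu/\pi$. Its imaginary part is also equal to $\pi\varrho\mathsf v$.
\end{proof}

\subsection{Spreading of eigenfunctions}

Let $m$ and $\eta$ be as in Section~\ref{s:gauss}. Let $\eta_*=N^{\gamma-1}$ and $N^\gamma\le L\le m$, where $\gamma>0$ is small. Let $\alpha_0$ be uniform, and put
\[
 \alpha_t=\alpha_0+\sum_jB_j(t)\omega_j,\qquad\eta_t=\eta-\nu t/\pi,\qquad G_t=(H_{\alpha_t}-E-\ii\eta_t)^{-1},
\]
where the $B_j$ are independent standard Brownian motions. Each $\alpha_t$ is uniform on the Jacobian. We stop at the time $t_*$ at which $\eta_t=\eta_*$.

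Call an eigenfunction of $H_{\alpha_{t_*}}$ \emph{new} if its eigenvalue is within $\eta_*$ of $E$. Let $\mathsf P$ be the spectral projection of $H_{\alpha_0}$ onto $[E-L\eta,E+L\eta]$.

\begin{proposition}\label{p:spread}
\begin{enumerate}
\item[(i)] Let $v$ be a unit vector such that $(\alpha_0,v)$ is independent of the $B_j$. With overwhelming probability, all new $\psi_k$ satisfy $|\langle v,\psi_k\rangle|^2\le2N^{2\gamma}/m$.
\item[(ii)] We have $\E\sum_{\psi_k\ \mathrm{new}}\|(1-\mathsf P)\psi_k\|_2^2\le CN^\gamma/L$.
\end{enumerate}
\end{proposition}

\begin{proof}
By It\^o's formula and Lemma~\ref{l:self},
\begin{equation}\label{ito}
 dG_t=-\sum_jG_tV_jG_t\,dB_j+\big(G_t\mathcal E_tG_t+G_t\mathcal E_t'\big)\,dt,\qquad\|\mathcal E_t\|\prec(N\eta_t)^{-1/2},\quad\|\mathcal E'_t\|\le C .
\end{equation}
The bounds from the local law hold at each fixed time. By Fubini's theorem, with overwhelming probability they hold outside a set of times of measure $N^{-D}$. Such times can be ignored, since all integrands are polynomially bounded.

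(i) Put $a_t=\im\langle v,G_tv\rangle$ and $b_t=\|G_tv\|_\infty^2+\|G_t^*v\|_\infty^2$. The Ward identity gives
\[
 \|G_tv\|_2^2=\|G_t^*v\|_2^2=a_t/\eta_t,\qquad\|G_t(x,\cdot)\|_2^2\prec1/\eta_t .
\]
Thus $a_0\le1/\eta$ and $b_0\prec1/\eta$. Also $\|\nabla G_tv\|_2^2\le C(\|G_tv\|_2^2+1)$. Stop the process when $a_t$ reaches $N^\gamma/\eta$ or $b_t$ reaches $N^{\gamma/2}/\eta$.

By \eqref{bessel}, the quadratic variation of $\langle v,G_tv\rangle$ is at most
\[
 C\int b_t\,(a_t/\eta_t+1)\,dt\prec N^{3\gamma/2}\eta^{-2}.
\]
Its total drift is $O_\prec(N^{\gamma/2}/\eta)$. The exponential martingale inequality gives $a_t\prec N^{3\gamma/4}/\eta$ up to the stopping time.

For $(G_tv)(x)$, split the left factor $G_t$ in the martingale term as $W_t+G^0_t$. For $W_t$, use the $L^2$ bound in \eqref{bessel}. For $G_t^0$, move the derivative onto $G^0_t$ and use the $L^1$ bound. The quadratic variation is then
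\[
 O_\prec\Big(\int\Big(\frac1{N\eta_t}\cdot\frac{N^\gamma}{\eta\eta_t}+e^Rb_t\Big)dt\Big)=O_\prec(1/\eta).
\]
The total drift is
\[
 O_\prec\Big(\int\eta_t^{-1/2}\Big((N\eta_t)^{-1/2}\Big(\frac{N^\gamma}{\eta\eta_t}\Big)^{1/2}+1\Big)dt\Big)=O_\prec(\eta^{-1/2}).
\]
The same bounds hold for $G_t^*v$. By elliptic regularity, $|G_tv|$ and $|G_t^*v|$ are H\"older continuous with constant $N^C$, so a net gives $b_t\prec1/\eta$ up to the stopping time.

Hence, with overwhelming probability, the process is not stopped before $t_*$. Finally, $|\langle v,\psi_k\rangle|^2\le2\eta_*a_{t_*}$.

(ii) Let $Q$ be the spectral projection of $H_{\alpha_0}$ onto $L\eta<|\lambda-E|\le N^{-1/4}$. It has rank $O(N)$. Put $a_t=\E\im\tr QG_t$. The counting bound after Theorem~\ref{t:LL} gives $a_0\le CN/L$. Since $\|QG_t\|_{\mathrm{HS}}^2=\|G_tQ\|_{\mathrm{HS}}^2=\im\tr QG_t/\eta_t$, equation \eqref{ito} yields
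\[
 \frac{da_t}{dt}\le N^{-\gamma/4}\frac{a_t}{\eta_t}+C\Big(\frac{Na_t}{\eta_t}\Big)^{1/2}+1 .
\]
Therefore $\sup_ta_t\le C(a_0+m)\le CN/L$, and $\E\sum\|Q\psi_k\|_2^2\le2\eta_*a_{t_*}\le CN^\gamma/L$.

For the rest of the spectrum, note that $\|\alpha_{t_*}-\alpha_0\|_\infty\prec\sqrt\eta$, by the boundedness of $\Pi$. So $\|(H_{\alpha_0}-E)\psi_k\|_2\prec\sqrt\eta$, and $\|(1-\mathsf P-Q)\psi_k\|_2^2\prec\eta N^{1/2}$. This is negligible.
\end{proof}

\section{Proof of main results}\label{s:end}

\subsection{Proof of Theorem~\ref{t:wave}}

Take $p_0=p+1$ and $L=N^{C_1\gamma}$. It suffices to prove the theorem for $\alpha_{t_*}$. With overwhelming probability there are $O(N^\gamma)$ new eigenfunctions. We number them consecutively, and pad the list with zeros. Fix $2p$ labels, and let $u_1,\dots,u_{2p}$ be the corresponding functions.

Put $v_j=\cP^{-1/2}\mathsf Pu_j$, where $\cP$ refers to $\alpha_0$. Let $\mathbf v$ be the tensor product of the $v_j$, with the last $p$ factors conjugated. Then $\mathcal F_{\alpha_0}(\mathsf Pu_1,\dots,\mathsf Pu_{2p})=\mathsf T(\mathbf v)$. Choose $\varsigma$ of modulus one with $\varsigma\mathsf T(\mathbf v)\ge0$, and let tildes denote a conditionally independent copy given $\alpha_0$. Since $\mathsf T$ depends only on $\alpha_0$,
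\[
 \E\big[|\mathsf T(\mathbf v)|\,\big|\,\alpha_0\big]=\mathsf T\big(\E[\varsigma\mathbf v\mid\alpha_0]\big)
 \le\|\mathsf T\|_{\mathrm{HS}}\Big(\E\Big[\prod_{j=1}^{2p}|\langle\tilde v_j,v_j\rangle|\,\Big|\,\alpha_0\Big]\Big)^{1/2}.
\]
Now $\langle\tilde v_j,v_j\rangle=\langle\cP^{-1}\mathsf P\tilde u_j,u_j\rangle$ and $\|\cP^{-1}\mathsf P\|\le2L^2$. By Proposition~\ref{p:spread}(i), each factor is $O(L^2N^\gamma m^{-1/2})$ with overwhelming probability. The powers of $m$ cancel against Proposition~\ref{p:HS}, and we obtain
\begin{equation}\label{proj}
 \E|\mathcal F_{\alpha_0}(\mathsf Pu_1,\dots,\mathsf Pu_{2p})|\le C(L^2N^\gamma)^pN^{-c},
\end{equation}
where $c$ does not depend on $\gamma$.

It remains to remove $\mathsf P$. Write $|u|_q^q=\E\,N^{-1}\int_X|\sqrt Nu|^q$. Apply \eqref{proj} with $p+1$ in place of $p$, with all points equal to $o$ and all labels equal. For small $\gamma$ this gives $|\mathsf Pu_j|_{2p+2}\le C$. By Theorem~\ref{t:deloc}, $|u_j|_{2p+2}\le N^{o(1)}$. Interpolation with Proposition~\ref{p:spread}(ii) gives
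\[
 |(1-\mathsf P)u_j|_{2p}\le N^{o(1)}(N^\gamma/L)^{c'},
\]
where $c'>0$ depends only on $p$. The map $g\mapsto gx$ sends $dg$ to normalized area. So, by H\"older's inequality, removing the projections in \eqref{proj} costs the same amount. Replacing the flat gauge of $\alpha_0$ by that of $\alpha_{t_*}$ costs $O_\prec(\sqrt\eta)$.

Now sum over the $O(N^{2p\gamma})$ choices of labels. Choose first $C_1$ large and then $\gamma$ small. \qed

\subsection{The covariance of the currents}

Write $V_j^{kl}=\langle\psi_k,V_j\psi_l\rangle$.

\begin{lemma}\label{l:cur}
There is $c_1>0$ such that, uniformly in $E\in I$,
\[
 \E\sum_{k,l,k',l'}\Big|N\sum_jV_j^{kl}V_j^{k'l'}-\mathsf v\,\delta_{kl'}\delta_{lk'}\Big|\le N^{-c_1}.
\]
The outer sum runs over eigenvalues within $N^{c_1-1}$ of $E$.
\end{lemma}

\begin{proof}
The inner sum is $-4\int J\cdot\Pi J'$, where $J=\bar\psi_k\nabla\psi_l$ and $J'=\bar\psi_{k'}\nabla\psi_{l'}$. Both forms have $L^2$ norm $O_\prec(N^{-1/2})$. Take $u$ to be a small multiple of $\log N$. By Lemma~\ref{l:hodge}, replacing $\Pi$ by $\Pi_u$ changes each term of the outer sum by $O_\prec(e^{-cu})$.

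By the mean value property, $\nabla\psi_l$ is the integral of $\psi_l$ against a fixed smooth kernel of bounded range, up to an error $O_\prec(N^{-1/2}|\lambda_l-E|)$. Since $\Pi_u$ is invariant, the expression becomes an integral of the moments in Theorem~\ref{t:wave} with $p=2$. The points lie within distance $Cu$ of $o$, and the total weight is at most $e^{Cu}$. We may therefore use the Gaussian formula.

The pairing $\delta_{kl}\delta_{k'l'}$ contributes nothing, because $\varphi'(0)=0$. The other pairing has coefficient
\[
 -4\int_{\HH}\nabla_x\varphi(x,y)\cdot\Pi_u(x,y)\nabla_y\varphi(x,y)\,dy .
\]
Since $\varphi'^2\in L^2(\HH)$, we may replace $\Pi_u$ by $\Pi^0$ at a cost $O(e^{-cu})$. By \eqref{berg}, the result is $\mathsf v$. Take $c_1$ small enough to absorb the number of terms.
\end{proof}

\subsection{Proof of Theorem~\ref{t:main}}

We use the following case of \cite[Theorem 1.9]{BH}.

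\begin{theorem}[Bourgade--Huang]\label{t:BH}
Let $\fs=\fs_N$ be random Nevanlinna functions, extended by $\fs(\bar w)=\overline{\fs(w)}$, whose values have all moments. Assume that their representing measures $\mu_N$ are locally finite sums of unit point masses. Write $\Psi=\prod_{i=1}^q\fs(w_i)$, and let $\Psi_i$ be this product without its $i$-th factor. Suppose that, for every $q\ge0$ and locally uniformly in $w,w_1,\dots,w_q\in\mathbb C\setminus\mathbb R$,
\begin{equation}\label{loop}
 \E\Big[(\fs(w)^2+1)\Psi+\sum_{i=1}^q\Psi_i\,\partial_{w_i}\frac{\fs(w)-\fs(w_i)}{w-w_i}\Big]\longrightarrow0 .
\end{equation}
Then $\mu_N$ converges in distribution to $\mathrm{Sine}_2$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{t:main}(i)]
Choose $I$ to contain $E$ in its interior. Put $\mathsf N=\pi\varrho N$ and $x_k=\mathsf N(\lambda_k-E)$. Let $n=N^{c_1/10}$, $w_*=\ii n$ and $z_*=E+w_*/\mathsf N$. Define
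\[
 \fs(w)=\sum_k\Big(\frac1{x_k-w}-\re\frac1{x_k-w_*}\Big),\qquad a_k=\frac1{x_k-w}-\frac1{x_k-w_*},
\]
and
\[
 A=\sum_ka_k\psi_k\psi_k^*=\mathsf N^{-1}\big(G(E+w/\mathsf N)-G(z_*)\big).
\]
The function $\fs$ has representing measure $\mu_E$, and its values are polynomially bounded in $N$. By \eqref{LLc}, $\tr A=\fs(w)-\ii+O_\prec(n^{-1/2})$. The counting bounds give $\sum_k|a_k|\prec1$, so $\fs(w)\prec1$.

The function $\Psi\tr V_jA$ is smooth and gauge invariant, so it is a function on the Jacobian. Its derivative $\partial_j$ has mean zero. Hence
\begin{equation}\label{ibp}
 \E\Big[\Psi\sum_j\partial_j\tr V_jA+\sum_i\Psi_i\sum_j\tr(V_jA)\,\partial_j\fs(w_i)\Big]=0 .
\end{equation}
The resolvent identity gives
\begin{align}
 \sum_j\partial_j\tr V_jA&=-\mathsf N\sum_{k,l}a_ka_l\sum_j|V_j^{kl}|^2-2\tr\big(\Sigma(z_*)A\big),\label{d1}\\
 \sum_j\tr(V_jA)\,\partial_j\fs(w_i)&=-\mathsf N\sum_{k,l}a_kb_l\sum_jV_j^{kk}V_j^{ll},\label{d2}
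\end{align}
where $b_l=(x_l-w_i)^{-2}-\re(x_l-w_*)^{-2}$.

We first discard the distant eigenvalues. Put $\mathsf w_k=N^{-1/2}$ if $\lambda_k\in I$, and $\mathsf w_k=(1+\lambda_k)^{1/2}$ otherwise. By \eqref{bessel}, delocalization and the symmetry of $V_j$,
\[
 \sum_j|V_j^{kl}|^2+\Big|\sum_jV_j^{kk}V_j^{ll}\Big|\prec\mathsf w_k\mathsf w_l,
\]
simultaneously for all $k,l$. We also have
\[
 |a_k|\le\frac{Cn}{(1+|x_k|)(n+|x_k|)},\qquad|b_k|\le\frac C{1+x_k^2}.
\]
The counting bounds give $\sqrt N\sum_k(|a_k|+|b_k|)\mathsf w_k\prec1$. The eigenvalues outside the window of Lemma~\ref{l:cur} contribute $O_\prec(nN^{-c_1}+nN^{-1/2})$ to this sum. We may therefore apply that lemma to the double sums in \eqref{d1} and \eqref{d2}.

We treat the last term of \eqref{d1} with Lemma~\ref{l:self}, which also gives $\pi\varrho\mathsf v=\nu/\pi$. Up to errors that are $O(N^{-c})$ in $L^1$, the right side of \eqref{d1} is
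\[
 -\frac\nu\pi\big[(\fs(w)-\ii)^2+2\ii(\fs(w)-\ii)\big]=-\frac\nu\pi\big(\fs(w)^2+1\big).
\]
The right side of \eqref{d2} is $-\frac\nu\pi\sum_ka_kb_k$ with the same accuracy. Up to $O_\prec(1/n)$, this equals
\[
 -\frac\nu\pi\sum_k\frac1{(x_k-w)(x_k-w_i)^2}=-\frac\nu\pi\,\partial_{w_i}\frac{\fs(w)-\fs(w_i)}{w-w_i}.
\]
Since $\Psi,\Psi_i\prec1$, the identity \eqref{ibp} gives \eqref{loop}. Theorem~\ref{t:BH} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}(ii)]
It suffices to treat $F(\mu)=F_0(\int\phi_1\,d\mu,\dots,\int\phi_q\,d\mu)$, where $\phi_i\in C_c^\infty(\mathbb R)$ and $F_0$ is smooth with bounded derivatives and $1\le F_0\le2$. Indeed, countably many such functions determine weak convergence. Put
\[
 Y=\frac1{|I|}\int_IF(\mu_E)\,dE,\qquad F_*=\E F(\mathrm{Sine}_2).
\]
Then $\partial_jY=\sum_ky_kV_j^{kk}$, where $|y_k|\le C$ and $y_k=0$ unless $\lambda_k$ is within $C/N$ of $I$.

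Divide this range into $O(N^{1-c_1})$ windows of length $N^{c_1-1}$. By Lemma~\ref{l:cur}, each window satisfies $\E\sum_j|\sum_ky_kV_j^{kk}|^2\le CN^{c_1-1}$. The triangle inequality gives
\[
 \E\sum_j|\partial_jY|^2\le CN^{1-c_1}.
\]

Now repeat \eqref{ibp} with an additional factor $Y$. The bounds in the proof of (i) give $\sum_j|\tr V_jA|^2\prec1/N$. So the new term, $\E\,\Psi\sum_j\tr(V_jA)\,\partial_jY$, tends to zero. Hence \eqref{loop} also holds under the prob\-a\-bil\-i\-ty measure with density $Y/\E Y$.

By Theorem~\ref{t:BH}, $\E[YF(\mu_E)]-F_*\E Y\to0$ for each $E$. Averaging over $E$ gives $\E Y^2-F_*\E Y\to0$. By (i), $\E Y\to F_*$. Thus $Y\to F_*$ in $L^2$.

For the spacings, apply this result on subintervals of $I$. It shows that the conclusion persists when $E$ has density proportional to $\varrho$. Let $g_k$ be the normalized spacings. By \eqref{LLc}, with overwhelming probability $I$ contains $n_I=(1+o(1))N\int_I\varrho$ eigenvalues, and all gaps in $I$ are $o(1)$. Hence, for $u>0$,
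\[
 \frac1{n_I}\sum_{\lambda_k\in I}(g_k-u)_+=\frac{\int_I\varrho(E)\,\mathbf 1\big(\mu_E((0,\pi u))=0\big)\,dE}{\int_I\varrho}+o(1).
\]
The right side converges in probability to the probability that $\mathrm{Sine}_2$ has no point in $(0,\pi u)$. This limit is differentiable in $u$, and minus its derivative is the tail of the GUE spacing distribution. The left side is convex in $u$, so its derivatives converge as well.
\end{proof}

\end{document}
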